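# Differentials on elliptic curves that become exact modulo $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A differential on a curve over a number field is exact if it is exact modulo all but finitely many primes. We show that on an elliptic curve without complex multiplication, a non-exact differential becomes exact modulo only $O(x^{3/4+\epsilon})$ primes of norm at most $x$. For the invariant differential, this is the known bound for supersingular primes. For the other de Rham classes, it was not known that these primes have density zero. We deduce that Ramanujan-type congruences for a sparse set of primes already force complex multiplication, and obtain a quantitative form of the $p$-curvature conjecture for unipotent connections on such curves.

## 1. Introduction

Let $E:Y^2=f(X)$ be an elliptic curve over a number field $K$, and let $\omega=dX/Y$. For a prime $\mathfrak p$ of good reduction and odd residue characteristic $p$, let $\alpha_{\mathfrak p}$ and $\beta_{\mathfrak p}$ be the coefficients of $X^{p-1}$ and $X^{p-2}$ in $f^{(p-1)/2}$ modulo $\mathfrak p$. The Cartier operator shows that
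$$(r+sX)\,\omega\ \text{ is exact modulo }\mathfrak p\iff r\alpha_{\mathfrak p}+s\beta_{\mathfrak p}=0 .$$
The Hasse invariant $\alpha_{\mathfrak p}$ is governed by the trace of Frobenius. No comparable description of $\beta_{\mathfrak p}$ is known. Zannier asked how the pair varies with $\mathfrak p$; see Katz [Ka] and Zannier [Za25, §8].

A basic form of the problem is whether $(\alpha_{\mathfrak p}:\beta_{\mathfrak p})$ can take one fixed value for a positive proportion of primes. For a rational differential $\mu$ on $E$, let $\Sigma(\mu)$ be the set of primes modulo which $\mu$ is defined and exact. Let $\pi_\mu(x)$ count those of norm at most $x$.

**Question 1.1.** *If $E$ has no complex multiplication and $\mu$ is not exact, does $\Sigma(\mu)$ have density zero?*

For $\mu=\omega$ we get the supersingular primes. Serre proved that they have density zero, and Elkies and Murty obtained the exponent $3/4$ [El91].

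For general $\mu$, the algebraisation theorems of the Chudnovskys [CC85], André [An04] and Bost [Bo01] show that infinitely many primes lie outside $\Sigma(\mu)$. Herblot [He12] and Tang [Ta18] refine such theorems to allow density hypotheses. These methods apply equally to curves with complex multiplication, where a non-exact differential can be exact above half of the rational primes (Theorem 4.2.1). They therefore cannot give density zero.

In this article we answer Question 1.1, with a power saving.

**Theorem.** *Let $E/K$ have no complex multiplication over $\overline{\mathbb Q}$, and let $\mu$ be a non-exact rational differential on $E$. For every $\epsilon>0$,*
$$\pi_\mu(x)\ll_{E,\mu,\epsilon}x^{3/4+\epsilon}.$$

A random model predicts $O(\log\log x)$ when the class of $\mu$ is not holomorphic, so the exponent should be far from the truth. The corresponding question over $\mathbb Q_p$, for a single $p$, is raised in [SB26, Question 8.13] and is not treated here.

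The proof uses the product formula. We consider abelian varieties isogenous to a large power of $E$, with the Hodge filtration split by $\mu$. At a prime in $\Sigma(\mu)$, Frobenius makes many of these objects congruent to each other. We use the congruences to propagate the zeros of an auxiliary polynomial.

The abelian varieties come from the construction of Kuga and Satake [KS67]. Extrapolation by Frobenius congruences goes back to Dobrowolski [Do79], and the simultaneous use of many primes appears in Perelli and Zannier [PZ84]. Congruences between Hecke translates are studied by Charles [Ch18].

**Plan.** In Section 2 we reduce to a statement about lines in de Rham cohomology.

Section 3 prepares the proof. We bound heights in §3.2 and count points in §3.3. In §3.4 we construct the reflections that produce the congruences, and in §3.5 we prove a zero estimate.

Section 4 proves the Theorem and describes the case of complex multiplication. Section 5 gives examples, and Section 6 treats unipotent connections.

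## 2. Formulation in de Rham cohomology

### 2.1. The conjugate line

For an elliptic curve over a finite field, the classes in $H^1_{dR}$ that become exact at the generic point form a line, the *conjugate line* [Ka72, §2]. It is stable under every endomorphism. It equals the Hodge line exactly when the curve is supersingular.

If $\Sigma(\mu)$ is infinite, the residues of $\mu$ vanish modulo infinitely many primes, hence vanish. Then $\mu=(r+sX)\omega+dh$ for some $r,s\in K$ and $h\in K(E)$. If $\mu$ is not exact, then up to a finite set $\Sigma(\mu)$ consists of the primes at which $(r+sX)\omega$ spans the conjugate line.

### 2.2. The holomorphic class

There are $O(x^{1/2})$ primes of degree greater than one and norm at most $x$. Thus only primes of degree one matter.

Suppose that $s=0$ and that $E$ has no complex multiplication. The argument of [El91] then applies over $K$. By Kaneko [Kan89], every supersingular $j$-invariant in $\mathbb F_p$ is a root of a class polynomial $H_D$ with $|D|\le 4\sqrt{p/3}$. Hence the supersingular primes of degree one and norm at most $x$ divide the numerator of
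$$\prod_{|D|\le4\sqrt{x/3}}H_D(j(E)).$$
This number is nonzero and has logarithmic height $O(x^{3/4+\epsilon})$, which proves the Theorem for $s=0$.

It remains to treat $\eta=(X+c)\omega$.

## 3. Preparation

### 3.1. Notation

After a change of variables, $f=X^3+a_4X+a_6$ and $a_4,a_6,c\in\mathcal O_K$. Fix $\overline{\mathbb Q}\subset\mathbb C$. A hat denotes tensor product with $\widehat{\mathbb Z}$, and a subscript $f$ denotes tensor product with the finite adeles $\mathbb A_f$.

Choose a basis of $V=H_1(E(\mathbb C),\mathbb Z)$. Let $L\subset\operatorname{End}(V)$ be spanned by
$$e_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad e_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad e_3=\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
with the form $(w,w)=\det w$. This basis is orthogonal, with norms $1,-1,-1$. The lattice $L$ contains twice every traceless element of $\operatorname{End}(V)$, and $\widehat L$ is stable under $\operatorname{Gal}(\overline{\mathbb Q}/K(E[2]))$.

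Let $k\ge3$ be odd, and give $H=\mathbb Q^k$ the standard form. Put $\Pi_0=L\oplus\mathbb Z^k$, a unimodular lattice.

Let $S=\bigwedge\mathbb Z^k$ with its standard inner product, and put
$$g=2^k,\qquad A=E\otimes S\simeq E^g,\qquad W=V\otimes S=H_1(A(\mathbb C),\mathbb Z).$$
We give $A$ the product polarisation $\lambda_A$. The copies of $\eta$ span a Lagrangian complement $U_A$ to the Hodge filtration of $H^1_{dR}(A)$.

Implied constants may depend on $E$, $\eta$ and $k$.

### 3.2. Moduli and heights

Let $\mathcal X/\mathbb Z[1/3]$ classify principally polarised abelian varieties $(B,\lambda)$ of dimension $g$, with a level $3$ structure and a Lagrangian complement $U$ to the Hodge filtration. It is an affine space bundle over the Siegel moduli scheme. The determinant $\mathcal L$ of the Hodge bundle is ample on the latter [FC90, Ch. V], hence on $\mathcal X$.

Fix sections $s_0,\dots,s_r$ of a power $\mathcal L^{\kappa}$ that give an immersion $\mathcal X\to\mathbb P^r$ over $\mathbb Z[1/3]$. Let $e$ bound their degrees on the affine fibres, and let $h$ be the resulting absolute logarithmic height.

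**Lemma 3.2.1.** *Let $y\in\mathcal X(\overline{\mathbb Q})$ lie over $(B,\lambda,U)$. Suppose that $\varphi:A\to B$ is an isogeny whose kernel is killed by $m$, that $\varphi^*\lambda=\nu\lambda_A$, and that $\varphi^*U=U_A$. Then $h(y)\ll\log 2m$.*

*Proof.* We first bound the $s_i$ at complex points, using the Hodge metrics. Let $\sigma$ be the length of the shortest nonzero period of $B$. Let $\upsilon\ge1$ be the norm of the projector onto the Hodge filtration along $U$. We claim that
$$\|s_i\|\ll\upsilon^e\sigma^{-g\kappa}.\tag{1}$$

Choose a period matrix $Z$ in Siegel's fundamental domain. Describe $U$ by a symmetric matrix $\Xi$, relative to the frame $dz$ and the complement of classes whose periods vanish on $\mathbb Z^g$. Since $\operatorname{Im}Z$ is bounded below, $\|\Xi\|\ll\upsilon$.

In this frame, $s_i$ is a polynomial in $\Xi$ whose coefficients are holomorphic and periodic in $Z$. The matrices in $SL_g(\mathbb Z)$ congruent to $1$ modulo $3$ preserve $s_i$, and act on polynomials in $\Xi$ with polynomial growth. Koecher's argument therefore applies: only semidefinite indices occur in the Fourier expansions. So the coefficients are bounded on the fundamental domain. Finally,
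$$\|dz_1\wedge\dots\wedge dz_g\|^2\asymp\det\operatorname{Im}Z\ll\sigma^{-2g}$$
by Minkowski's theorem for $\mathbb Z^g$. This proves (1).

Now let $(E,\eta)$ vary in the Weierstrass family over $\mathcal R[1/\Delta]$, where $\mathcal R=\mathbb Z[a_1,a_2,a_3,a_4,a_6,c]$. The data defining $y$ extend over a connected finite étale cover of $\operatorname{Spec}\mathcal R[1/\Delta]_{\mathbb Q}$. Let $\varpi$ be the top form on $B$ that pulls back to the product of the invariant differentials, and put $f_i=s_i/\varpi^\kappa$. Since $\varphi$ is a similitude of the Hodge metrics, (1) gives
$$|f_i|\ll\upsilon(E,\eta)^e\left(\frac{m}{\sigma(E)\|\omega\|}\right)^{g\kappa}\tag{2}$$
at every complex point of the cover.

Multiplying the $s_i$ by a power of $3$, we may assume that they are integral over the sections on the level one moduli stack over $\mathbb Z$. Consider a discrete valuation ring of the function field of the cover that contains $\mathcal R[1/\Delta]$. Over it, $B$ has good reduction, and $\varphi^*$ is an injection of de Rham lattices with cokernel killed by $m$. Hence the matrix describing $U$ has denominator dividing $m$. Also, an integral generator of $\mathcal L$ is an integral multiple of $\varpi$. Thus $m^ef_i$ lies in the valuation ring.

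It follows that the characteristic polynomial of $m^ef_i$ has coefficients in $\mathcal R[1/\Delta]$. Near a nodal cubic, the right side of (2) grows at most like a power of $\log|1/\Delta|$. So these coefficients lie in $\mathcal R$.

Specialising, we get projective coordinates $m^ef_i$ for $y$ that are algebraic integers. By (2), all their conjugates are $O(m^{e+g\kappa})$. $\square$

### 3.3. Lattices and their points

Let $\theta_0$ be the parity operator on $S$. For $1\le i\le k$, let $\theta_i$ be exterior multiplication by the $i$-th basis vector minus its adjoint. We embed $\Pi_0$ in $\operatorname{End}(W)$ by
$$w+\xi\longmapsto w\otimes\theta_0+1\otimes\sum_i\xi_i\theta_i .$$
Then $u^2=-(u,u)$ and $u^*=-u$, where $*$ is the adjoint for $\lambda_A$. The ring $C$ generated by $\Pi_0$ is its Clifford algebra. It has the usual basis of units $e_I$, indexed by the subsets of the $k+3$ basis vectors.

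Let $\mathcal G$ be the group of $\gamma\in C_f^\times$ that normalise $\Pi_{0,f}$ and satisfy $\gamma^*\gamma\in\mathbb A_f^\times$. It contains $GL(\widehat V)\otimes1$. It also contains every vector $u$ with $(u,u)\in\mathbb Q^\times$. Conjugation by $u$ is $-s_u$, where $s_u$ is the reflection in $u$.

By a *lattice* $\Pi$ we shall mean $\gamma\widehat\Pi_0\gamma^{-1}$ for some $\gamma\in\mathcal G$. It is self-dual.

Let $B_\gamma$ be the abelian variety, quasi-isogenous to $A$, with Tate module $\gamma\widehat W$. A positive rational multiple of $\lambda_A$ is a principal polarisation of $B_\gamma$, and $U_A$ gives it a complement. Let $Y(\Pi)\subset\mathcal X(\overline{\mathbb Q})$ be the set of points so obtained, from all $\gamma$ giving $\Pi$ and all level structures. Multiplying $\gamma$ by a scalar does not change these points.

**Lemma 3.3.1.** *Suppose that $\gamma\widehat\Pi_0\gamma^{-1}\subset n^{-1}\widehat\Pi_0$. After multiplying $\gamma$ by a scalar,*
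$$\gamma\in\widehat C,\qquad(2n)^{k+3}\gamma^{-1}\in\widehat C.$$
*In particular $|Y(\Pi)|\ll1$. If $p$ is odd and $\Pi_p=\Pi_{0,p}$, we may take $\gamma_p\in C_p^\times$.*

*Proof.* Scale $\gamma=\sum\gamma_Ie_I$ so that the $\gamma_I$ generate $\widehat{\mathbb Z}$. Since $k+3$ is even, each $e_I\ne1$ anticommutes with half of the $e_{I'}$. Hence
$$2^{k+3}\gamma_I\,\gamma^{-1}=\sum_{I'}e_{I'}\,\bigl(\gamma e_I^{-1}e_{I'}^{-1}\gamma^{-1}\bigr)\in n^{-(k+3)}\widehat C .$$
This proves the first assertion, and with it the last. The case $n=1$, applied to the quotient of two elements giving $\Pi$, bounds $|Y(\Pi)|$. $\square$

Put
$$T(\Pi)=\Pi\cap L_f,\qquad\Lambda(\Pi)=\Pi\cap H.$$
The second is a positive definite integral $\mathbb Z$-lattice of rank $k$. By self-duality, the two projections of $\Pi$ are the duals $T^\vee$ and $\widehat\Lambda^\vee$. The lattice $\Pi$ is obtained by gluing along an isomorphism $T^\vee/T\simeq\Lambda^\vee/\Lambda$.

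**Lemma 3.3.2.** *Let $N\ge2$.*

1. *For $o\in O(H)$, we have $Y(o\Pi)=Y(\Pi)$.*
2. *Suppose that $N\widehat L\subset T(\Pi)\subset\widehat L$. Then the points of $Y(\Pi)$ have height $O(\log N)$. For each $p\nmid2N$, some $o\in O(H)$ satisfies $(o\Pi)_p=\Pi_{0,p}$.*
3. *The union $Y_N$ of the $Y(\Pi)$ with $T(\Pi)=N\widehat L$ has $O(N^{3k+24})$ elements. It is stable under $\operatorname{Gal}(\overline{\mathbb Q}/K(E[2]))$.*

*Proof.* (1) The group $O(H)$ is generated by reflections. A nonzero vector of $H$ acts on $A$ as a quasi-isogeny that preserves $U_A$ and scales $\lambda_A$.

(2) The discriminant of $\Lambda$ is at most $N^6$. So $\Lambda$ has index $O(N^3)$ in a maximal lattice of $H$. The maximal lattices form one genus, hence finitely many classes [OM63, §§91, 103]. By (1), we may therefore assume that $n\widehat\Pi_0\subset\Pi$ with $n\ll N^4$. By duality $\Pi\subset n^{-1}\widehat\Pi_0$, and Lemmas 3.3.1 and 3.2.1 give the height bound.

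If $p\nmid2N$, then $\Pi_p=L_p\oplus\Lambda_p$ with $\Lambda_p$ unimodular. The unimodular lattices of $H_p$ form one orbit under $O(H_p)$, in which $O(H)$ is dense.

(3) A Minkowski-reduced Gram matrix of $\Lambda$ has diagonal $b_1\le\dots\le b_k$ with $\prod b_i\ll N^6$. For $i<j$, its $(i,j)$ entry is at most $b_i$ in absolute value. There are $O(N^7)$ possible diagonals. For each of them, the number of matrices is
$$\ll\prod_ib_i^{k-i}\le\Bigl(\prod_ib_i\Bigr)^{(k-1)/2}\ll N^{3k-3}.$$
There are at most $N^{18}$ gluing maps, since $T^\vee/T$ has three generators and order $N^6$. Now use (1) and Lemma 3.3.1.

The Galois group acts through $GL(\widehat V)\otimes1\subset\mathcal G$ and preserves $\widehat L$ and $U_A$. This gives the last assertion. $\square$

### 3.4. Reflections

Call $\Pi$ *$(\rho,j)$-good* if $\Lambda(\Pi)$ contains $k$ independent vectors of length at most $\rho$, and also contains $5j$ orthonormal vectors.

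The next proposition enlarges $T(\Pi)$ by a reflection in the positive definite rational space $\mathbb Qv\oplus H$. In the application, $v$ comes from Frobenius.

**Proposition 3.4.1.** *Let $\rho$ be a positive integer, let $t=k^2\rho^2$, and let $\Pi$ be $(\rho,j+1)$-good. Let $v\in\widehat L$ be such that $(v,v)$ is a positive integer. Suppose that $T=T(\Pi)\subset T'\subset\widehat L$ are $\widehat{\mathbb Z}$-modules and that, for a positive integer $n$,*
$$(T',v)=n\widehat{\mathbb Z},\qquad T\cap v^\perp=T'\cap v^\perp,\qquad t^2(v,v)\le n^2 .$$
*Then there is $\xi\in\Lambda(\Pi)^\vee$ such that $u=-(t/n)v+\xi$ has norm $(u,u)=2t$, the lattice $s_u\Pi$ is $(5t,j)$-good, and $T(s_u\Pi)=T'$.*

*Proof.* Fix $5(j+1)$ orthonormal vectors in $\Lambda=\Lambda(\Pi)$, and call five of them $\varepsilon_0,\dots,\varepsilon_4$.

Every $w\in T^\vee$ has a *short lift* $w+\xi\in\Pi$, meaning that $\xi\in\Lambda^\vee$ has length at most $k\rho/2$ and is orthogonal to all the fixed vectors. Indeed, reduce any lift modulo the $k$ short vectors, and then subtract its components along the orthonormal vectors, which are integers.

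Choose $z\in T'$ with $(z,v)=n$. Both $z$ and $v/n$ lie in $T^\vee$. Write a short lift of $z-(t/n)v$ as $z+u_0$, so that $u_0\in\mathbb Qv\oplus H$. Since $(u_0,z)=-t$,
$$(u_0,u_0)=(z+u_0,z+u_0)+2t-(z,z)\in\widehat{\mathbb Z}\cap\mathbb Q=\mathbb Z .$$
This integer is at most $1+t/4$. By the four-square theorem, we can choose integers $c_i$ so that
$$u=u_0+\varepsilon_0+\sum_{i=1}^4c_i\varepsilon_i$$
has norm $2t$. We have $z+u\in\Pi$ and $(u,\varepsilon_0)=1$.

Let $w\in L_f$ and $q=(w,v)/n$. Then $s_uw=w+qu$. If this lies in $\Pi$, pairing with $\varepsilon_0$ shows that $q\in\widehat{\mathbb Z}$. For such $q$,
$$s_uw\equiv w-qz\pmod\Pi,\qquad w-qz\in v^\perp .$$
Therefore $T(s_u\Pi)=(T\cap v^\perp)\oplus\widehat{\mathbb Z}z=T'$.

It remains to find short vectors in $\Lambda'=\Lambda(s_u\Pi)$. This lattice contains $\Lambda\cap u^\perp$, and in particular the $5j$ unused orthonormal vectors. The map $b\mapsto b-(b,u)\varepsilon_0$ projects $\Lambda$ onto $\Lambda\cap u^\perp$. It yields $k-1$ independent vectors there, of length at most $\rho(1+\sqrt{2t})\le5t$.

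Finally, let $m$ be a short lift of $-v/n$. Then $(m,m)\le2t$, and
$$(m,u)=(m,z+u)+1$$
is an integer of absolute value at most $2t$. Adding a multiple of $\varepsilon_0$, we arrange that $(m,u)=1$ and that $m$ has length at most $5t$. The vector $s_um=m-u/t$ has no component along $v$, so it lies in $\Lambda'$. It is not orthogonal to $u$, so it is independent of the previous $k-1$ vectors. $\square$

### 3.5. A zero estimate

Suppose now that
$$k=k_0+k_1,\qquad k_1=3I+24+5J,$$
with positive integers $k_0,I,J$, and put $d=2k_0$. The complement $U$ enters here: it supplies half of the $d$ independent coordinates.

**Proposition 3.5.1.** *After renumbering the $s_i$, there is an integer $C_0$ with the following property. Let $R\ge C_0$ be an integer and $N=R^I$. Let $P$ be a homogeneous polynomial of degree $D\ge1$ in $d+1$ variables, with $C_0D^4\le N$. Suppose that $P(s_0,\dots,s_d)$ vanishes on $Y(\Pi)$ for every $(C_0R,J)$-good $\Pi$ with $T(\Pi)=N\widehat L$. Then $P=0$.*

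*Proof.* We construct a real $d$-dimensional family in $\mathcal X(\mathbb C)$, and approximate each of its points by a zero of $P$.

*Step 1: the family.* For a nonzero isotropic $n\in\Pi_{0,\mathbb C}$, the subspace $\ker n=\operatorname{im}n$ of $W_{\mathbb C}$ is Lagrangian. The map $[n]\mapsto\ker n$ is injective. Indeed, if $n'$ is not proportional to $n$, choose $u$ with $(u,n)=0\ne(u,n')$. Then $u$ preserves $\ker n$, while $un'+n'u$ is a nonzero scalar, so $\ker n\ne\ker n'$. The map is equivariant and its source is homogeneous, so it is an immersion.

Let $n_\omega,n_\eta\in L_{\mathbb C}$ be nilpotent elements whose kernels are the lines of $V_{\mathbb C}$ annihilated by $\omega$ and $\eta$. Near $(A,U_A)$, the manifold $\mathcal X(\mathbb C)$ is the space of pairs of Lagrangians near $(\ker n_\omega,\ker n_\eta)$. An isometric embedding $\iota:L_{\mathbb C}\to\Pi_{0,\mathbb C}$ near the inclusion thus defines a point
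$$\Phi(\iota)=(\ker\iota n_\omega,\ \ker\iota n_\eta)\in\mathcal X(\mathbb C).$$

The functionals $(n_\omega,\cdot)$ and $(n_\eta,\cdot)$ are independent. They remain so on the span $L'$ of some two of the $e_i$. For small $\tau\in(L'_{\mathbb C})^{k_0}=\mathbb C^d$ and $\delta\in L_{\mathbb R}^{k_1}$, use the binomial series to define
$$\Theta=\Bigl(1-\sum_i(\cdot,\tau_i)\tau_i-\sum_i(\cdot,\delta_i)\delta_i\Bigr)^{1/2}.$$
Then
$$\iota_{\tau,\delta}(w)=\bigl(\Theta w;\ (w,\tau_1),\dots,(w,\tau_{k_0}),\ (w,\delta_1),\dots,(w,\delta_{k_1})\bigr)$$
is an isometric embedding. By the choice of $L'$, the map $\tau\mapsto\Phi(\iota_{\tau,0})$ is an immersion at $0$.

After renumbering the $s_i$, there is therefore a small $r_0>0$ such that
$$\Psi_\delta(\tau)=(s_1/s_0,\dots,s_d/s_0)\bigl(\Phi(\iota_{\tau,\delta})\bigr)$$
is biholomorphic on the polydisc of radius $10r_0$, with bounds uniform for small $\delta$.

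*Step 2: approximation.* Given $\tau\in[-r_0,r_0]^d$, choose $z_1,\dots,z_k\in L$ as follows:

- $k_0$ vectors within distance $1$ of the $N\tau_i$;
- the $3I$ *digits* $R^ie_j$, for $0\le i<I$ and $1\le j\le3$;
- $5J$ zero vectors;
- $24$ correction vectors, to be determined.

Let $\delta$ consist of the digits divided by $N$, followed by zeros. It is independent of $\tau$ and has size $O(1/R)$.

Let $G=\operatorname{diag}(1,-1,-1)$, so that $(w,Gw)$ is the Euclidean square norm on $L$. Let $\Theta'$ be an integer matrix obtained by rounding $\Theta(N-C_1G)$. Summing over the first three kinds of vectors, we get an integral quadratic form
$$Q(w)=N^2(w,w)-(\Theta'w,\Theta'w)-\sum(w,z_i)^2=2C_1N\,(\Theta w,\Theta Gw)+O(N).$$
The error refers to the coefficients, and is independent of $C_1$ when $N\ge C_1^2$.

Since $\Theta$ is close to $1$, a large fixed $C_1$ makes the matrix of $Q$ diagonally dominant. Then $Q$ is a combination of six squares of the forms $w_i^2$ and $(w_i\pm w_j)^2$, with nonnegative integer coefficients of size $O(N)$. By the four-square theorem and the unimodularity of $L$, it is a sum of $24$ squares $(w,z_i)^2$ with $z_i=O(\sqrt N)$. These are the correction vectors.

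The map
$$\psi:L\to\Pi_0,\qquad\psi(w)=\bigl(\Theta'w;\ (w,z_1),\dots,(w,z_k)\bigr)$$
multiplies the form by $N^2$. Its image is primitive, because $e_1,e_2,e_3$ are digits. Also,
$$\psi/N=\iota_{\tau,\delta}+O(N^{-1/2}).\tag{3}$$

The lattice $\psi(L)^\perp$ is the kernel of the adjoint $\Pi_0\to L$. This adjoint sends the basis vectors to vectors of size $O(N)$, among them the digits. Expanding the other images in base $R$ gives $k+3-3I$ elements of the kernel. The relations between consecutive digits give $3(I-1)$ more. These $k$ elements are independent and have length $O(R)$. The zero vectors among the $z_i$ supply $5J$ orthonormal elements of the kernel.

By Witt's theorem, a rational isometry $o$ of $\Pi_{0,\mathbb Q}$ carries $\psi/N$ to the inclusion. It is a product of reflections, so up to sign it is conjugation by a rational $\gamma\in\mathcal G$. The lattice $\Pi=o\widehat\Pi_0$ has $T(\Pi)=N\widehat L$ and is $(C_0R,J)$-good for large $C_0$. Transport by $\gamma^{-1}$ identifies $B_\gamma$ and its complement with $\Phi(\psi/N)$. Thus $\Phi(\psi/N)\in Y(\Pi)$.

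*Step 3: conclusion.* Put $F(\tau)=P(1,\Psi_\delta(\tau))$. By (3), every point of $[-r_0,r_0]^d$ is within $O(N^{-1/2})$ of a complex zero of $F$.

For $0\le t\le2$, consider the filled ellipse with foci $\pm r_0$ and semi-major axis $r_0\cosh t$. Let $m(t)$ be the maximum of $|F|$ on its $d$-th power. By the three circles theorem, $\log m(t)$ is convex.

The image under $\Psi_\delta$ of the region for $t=1$ contains a ball of fixed radius, and the image for $t=2$ is bounded. Since $P$ has degree $D$, we get $m(2)\le e^{O(D)}m(1)$. Convexity now gives $m(1/D)\ll m(0)$.

The ellipse for $t=1/D$ contains the $r_0/(2D^2)$-neighbourhood of $[-r_0,r_0]$. Cauchy's estimate and the nearby zeros give
$$m(0)\ll D^2N^{-1/2}m(0).$$
For large $C_0$ this forces $m(0)=0$. Hence $F=0$, and so $P=0$. $\square$

## 4. Main Theorems

### 4.1. Non CM case

**Theorem 4.1.1.** *If $E$ has no complex multiplication over $\overline{\mathbb Q}$ and $\eta=(X+c)\omega$, then $\pi_\eta(x)\ll_{E,\eta,\epsilon}x^{3/4+\epsilon}$.*

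Together with Section 2, this proves the Theorem of the Introduction.

*Proof.* *Step 1: parameters.* Fix an even integer $a\ge4$, and put
$$b=6a+5,\qquad J=3(b-a),\qquad I=2^{J+1}b,\qquad k_1=3I+24+5J .$$
Choose $k_0$ so that $2k_0>a(3k_1+24)$ and $k=k_0+k_1$ is odd.

By Serre's open image theorem [Se72], there is an odd prime $\ell$ such that $\operatorname{Gal}(\overline{\mathbb Q}/K)$ acts irreducibly on $L/\ell L$. This is the only use of the hypothesis on $E$. All these data are fixed, and $x$ is large.

Let $R$ be the least power of $\ell$ such that $M=R^{2^{J+1}}$ satisfies $M^{a-1}\ge4\sqrt x$. Then $M\asymp x^{1/(2a-2)}$. Put
$$N=M^b=R^I,\qquad D=M^{3a/2+1},$$
so that $N=MD^4$.

*Step 2: Frobenius vectors.* Let $\mathcal P$ be the set of primes $\mathfrak p\in\Sigma(\eta)$ of degree one with $\sqrt x<p\le x$. For large $x$, they are unramified and prime to $6\ell$ and to the discriminant of $E$. It suffices to bound $|\mathcal P|$.

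Let $\mathfrak P$ be a place of $\overline{\mathbb Q}$ above $\mathfrak p\in\mathcal P$. It identifies the prime-to-$p$ Tate modules of $E$ and of its reduction $\overline E$. Let $\pi$ be the Frobenius endomorphism, with trace $a_{\mathfrak p}$. Away from $p$, the element $2(2\pi-a_{\mathfrak p})$ lies in $\widehat L$ and has norm $4(4p-a_{\mathfrak p}^2)>0$.

Divide it by a positive integer prime to $p$ to make it primitive at every prime other than $p$. This gives
$$v_{\mathfrak P}\in\operatorname{End}(\overline E)\otimes\mathbb Z_{(p)},$$
whose norm is an integer in $[1,16x]$. We regard it as a primitive vector of $\widehat L$ by giving it, at $p$, any primitive component of the same norm.

Choose one place $\mathfrak P$ above each $\mathfrak p$. There is a subset $\mathcal P'$, with $|\mathcal P'|\ge|\mathcal P|/M^3$, on which the $v_{\mathfrak P}$ are congruent modulo $M$ to a single primitive $v_1\in L_\ell$. By irreducibility, $v_1$ and two of its Galois conjugates form a basis $v_1,v_2,v_3$ of $L_\ell$. Conjugating the places, we obtain the following.

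> $(\ast)$ For each $i\in\{1,2,3\}$ and each $\mathfrak p\in\mathcal P'$, there is a prime of $K(E[M])$ over $\mathfrak p$ such that $v_{\mathfrak P}\equiv v_i\pmod M$ for every $\mathfrak P$ above it.

*Step 3: a chain of sets.* For $0\le j\le J$, write $j=3q+i_0$ with $0\le i_0\le2$, and put $n_j=M^{b-q-1}$. Define
$$T_j=\bigl\{w\in\widehat L:\ (w,v_i)\in n_j\mathbb Z_\ell\text{ for }i\le i_0,\ \ (w,v_i)\in n_jM\mathbb Z_\ell\text{ for }i>i_0\bigr\}.$$
Then
$$N\widehat L=T_0\subset T_1\subset\dots\subset T_J=M^a\widehat L.$$

Suppose that $j<J$, and that $v\in\widehat L$ is primitive with $v\equiv v_{i_0+1}\pmod M$. Since $T_{j+1}\subset n_j\widehat L$,
$$(T_{j+1},v)=n_j\widehat{\mathbb Z},\qquad T_j=\{w\in T_{j+1}:(w,v)\in n_jM\widehat{\mathbb Z}\}.\tag{4}$$
In particular $T_j\cap v^\perp=T_{j+1}\cap v^\perp$.

Put $\rho_0=C_0R$, $t_j=k^2\rho_j^2$ and $\rho_{j+1}=5t_j$. For $j<J$ we have $t_j\ll R^{2^J}=M^{1/2}$. So for large $x$,
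$$t_j\le M<\tfrac12\sqrt x,\qquad16x\,t_j^2\le M^{2a}\le n_j^2 .\tag{5}$$

Let $\mathcal Y_j$ be the union of the $Y(\Pi)$ over the $(\rho_j,J-j)$-good lattices with $T(\Pi)=T_j$. By Lemma 3.3.2, its points have height $O(\log M)$, and $\mathcal Y_J\subset Y_{M^a}$.

*Step 4: the auxiliary polynomial.* The points of $Y_{M^a}$ and their conjugates over $\mathbb Q$ number $O(M^{a(3k+24)})$. The number of monomials of degree $D$ in $d+1$ variables is at least
$$D^d/d!=M^{3ak_0+2k_0}/d!.$$
By the choice of $k_0$, this is more than twice the number of points.

The forms vanishing at all these points make up a subspace defined over $\mathbb Q$. Its logarithmic height is at most the sum of the heights of the evaluation vectors, each of which is $O(D\log M)$. By Siegel's lemma [BV83], a rational subspace of dimension $n$ and logarithmic height $h_0$ contains a nonzero integer vector of logarithmic size at most $h_0/n$.

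We obtain a nonzero homogeneous $P$ of degree $D$, with integer coefficients of size $\exp(O(D\log M))$, such that $P(s_0,\dots,s_d)$ vanishes on $\mathcal Y_J$.

*Step 5: congruences.* By Proposition 3.5.1, $P$ does not vanish on all of $\mathcal Y_0$. Hence there are $j<J$ and $y\in\mathcal Y_j$ such that $P$ vanishes on $\mathcal Y_{j+1}$ but $P(y)\ne0$.

Let $\mathfrak P$ be any place supplied by $(\ast)$ for $i=i_0+1$. We claim that $y$ is congruent modulo $p$, at $\mathfrak P$, to a point of $\mathcal Y_{j+1}$.

Let $y$ come from $\gamma\in\mathcal G$, with lattice $\Pi$. The action of $O(H)$ preserves $T(\Pi)$ and goodness. So by Lemmas 3.3.1 and 3.3.2, we may assume that $\Pi_p=\Pi_{0,p}$ and $\gamma_p\in C_p^\times$.

By (4) and (5), Proposition 3.4.1 applies with $v=v_{\mathfrak P}$ and $T'=T_{j+1}$. It gives a vector
$$u=-(t_j/n_j)\,v_{\mathfrak P}+\xi,\qquad(u,u)=2t_j,$$
such that $B_{u\gamma}$, with any level structure, lies in $\mathcal Y_{j+1}$. Here $\xi$ is rational and $p$-integral, and $p\nmid2t_jn_j$. Thus $u_p\in C_p^\times$. Both $B_\gamma$ and $B_{u\gamma}$ are therefore isogenous to $A$ by isogenies of degree prime to $p$.

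Modulo $\mathfrak P$, the vector $u$ is an actual element of $\operatorname{End}(\overline A)\otimes\mathbb Z_{(p)}$, and it is invertible because $u^*u=2t_j$. It carries the prime-to-$p$ Tate module of $B_\gamma$ onto that of $B_{u\gamma}$. So it induces an isomorphism of the reductions.

This isomorphism respects the polarisations, since they are principal and proportional. It respects the complements, since $\eta$ spans the conjugate line, which $v_{\mathfrak P}$ preserves. Transporting the level structure gives $y'\in\mathcal Y_{j+1}$ with the same reduction as $y$. Both points are defined over a division field of $E$ of level prime to $p$, which is unramified at $\mathfrak p$. This proves the claim.

Since $P(y')=0$, we conclude that
$$|P(s_0(y),\dots,s_d(y))|_{\mathfrak P}\le|p|_{\mathfrak P}\max_{0\le i\le r}|s_i(y)|_{\mathfrak P}^D .\tag{6}$$

*Step 6: the product formula.* Normalise the places above a rational prime to have total weight one. The places above a given prime of $K(E[M])$ then have weight at least $1/([K:\mathbb Q]M^4)$.

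Apply the product formula to the nonzero number $P(y)$, using (6) at the places in $(\ast)$ and the trivial bound elsewhere. We get
$$\frac{|\mathcal P'|\log x}{M^4}\ll D\,h(y)+D\log M\ll D\log M .$$
Therefore
$$|\mathcal P|\ll M^7D=M^{3a/2+8}\ll x^{(3a+16)/(4a-4)}.$$
The exponent tends to $3/4$ as $a\to\infty$. $\square$

### 4.2. CM case

For comparison we record the following standard fact. It shows that the hypothesis of Theorem 4.1.1 is necessary.

**Theorem 4.2.1.** *Suppose that $E$ has complex multiplication defined over $K$. Let $\eta_0$ span the eigenline of $H^1_{dR}(E)$ complementary to $\omega$, and let $\mu$ be a non-exact differential of the second kind. Up to a finite set, $\Sigma(\mu)$ is:*

1. *the set of supersingular primes, if $[\mu]\in K\omega$;*
2. *the set of ordinary primes, if $[\mu]\in K\eta_0$;*
3. *empty, otherwise.*

*Proof.* For almost all $\mathfrak p$, a fixed nonscalar endomorphism has distinct eigenvalues modulo $\mathfrak p$. It preserves the conjugate line, which must then be one of the two eigenlines. That line is the Hodge line exactly in the supersingular case. $\square$

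## 5. Examples

### 5.1. The pair $(\alpha_p,\beta_p)$

**Corollary 5.1.1.** *Let $E/\mathbb Q$ have no complex multiplication, and let $F$ be a nonzero homogeneous polynomial in two variables over $\mathbb Z$. Then $F(\alpha_p,\beta_p)=0$ in $\mathbb F_p$ for $O(x^{3/4+\epsilon})$ primes $p\le x$.*

*Proof.* The pair $(\alpha_p,\beta_p)$ is nonzero by §2.1. We may assume that $F$ is irreducible. The case $\beta_p=0$ is the Theorem for $\mu=X\omega$.

Otherwise, let $\vartheta$ be a root of $F(\cdot,1)$. For large $p$, the equation gives a prime of degree one of $\mathbb Q(\vartheta)$ at which $\alpha_p=\vartheta\beta_p$. Apply the Theorem to $(1-\vartheta X)\omega$. $\square$

In particular, $(\beta_p/\alpha_p)_p$, defined arbitrarily at the supersingular primes, satisfies no nonzero polynomial over $\mathbb Q$ in the ring $\prod_p\mathbb F_p/\bigoplus_p\mathbb F_p$. Questions of this kind are studied in [LZ25] and [MS26].

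### 5.2. Ramanujan-type congruences

For $z\ne0,1$, let
$$E_z:\ Y^2=X\Bigl(X^2+(1-z)X-\tfrac14z(1-z)\Bigr).$$

**Corollary 5.2.1.** *Let $a,b,z\in K$, with $(a,b)\ne(0,0)$ and $z\ne0,1$. If $E_z$ has no complex multiplication, the congruence*
$$\sum_{n=0}^{p-1}(an+b)\frac{(1/2)_n^3}{n!^3}z^n\equiv0\pmod{\mathfrak p}$$
*holds for $O(x^{3/4+\epsilon})$ primes of norm at most $x$.*

*Proof.* Put $m=(p-1)/2$, and work first with variable $z=4\lambda(1-\lambda)$. Let $F(z)$ be the sum for $(a,b)=(0,1)$. Clausen's identity gives
$$F(4\lambda(1-\lambda))=\Bigl(\sum_{n\le m}\frac{(1/2)_n^2}{n!^2}\lambda^n\Bigr)^2\quad\text{in }\mathbb F_p[\lambda],$$
because both sides have degree less than $p$ and agree modulo $\lambda^p$.

The curve $E_z$ is the twist of the Legendre curve by $2\lambda-1$. Its Hasse invariant therefore satisfies $\alpha(z)^2=(1-z)^mF(z)$. Hence
$$azF'+bF=(1-z)^{-m}\,\alpha\cdot(2az\,\alpha'+b'\alpha),\qquad b'=b-\frac{az}{2(1-z)}.$$

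The factor $\alpha$ vanishes exactly when $\omega$ is exact modulo $\mathfrak p$. The last factor vanishes exactly when $\mu=2az\,\partial_z\omega+b'\omega$ is exact modulo $\mathfrak p$. The Kodaira–Spencer map is nonzero for $z\ne0,1$, so $\mu$ is not exact in characteristic zero. Apply the Theorem to $\omega$ and $\mu$. $\square$

By contrast, the congruence holds for every odd $p$ in Van Hamme's example $(a,b,z)=(4,1,-1)$ [VH97]. The curve $E_{-1}$ has complex multiplication by $\mathbb Z[\sqrt{-2}]$.

## 6. General unipotent connections

**Proposition 6.1.** *Let $E/K$ have no complex multiplication. Let $(\mathcal V,\nabla)$ be a nontrivial connection over $K(E)$ that is an iterated extension of trivial connections. Then its $p$-curvature vanishes for $O(x^{3/4+\epsilon})$ primes of norm at most $x$.*

*Proof.* Let $\mathcal V_0\subsetneq\mathcal V$ be the span of the horizontal sections, with horizontal basis $b_1,\dots,b_n$. Lift a nonzero horizontal section of $\mathcal V/\mathcal V_0$ to $b$, and write $\nabla b=\sum\mu_ib_i$. Some $\mu_i$ is not exact, since otherwise $b$ could be corrected to a horizontal section outside $\mathcal V_0$.

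Thus $\mathcal V$ has a subquotient of rank two with extension class $\mu_i$. For almost all $\mathfrak p$, vanishing of the $p$-curvature passes to this subquotient. By Cartier's theorem, its reduction then has a horizontal basis, which means that $\mathfrak p\in\Sigma(\mu_i)$. The Theorem applies. $\square$

The trace of an exact differential is exact. So the same bound holds for a differential on any curve whose trace to some elliptic quotient without complex multiplication is not exact. We do not settle the analogue of Question 1.1 for general curves of higher genus.
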